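\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\HS}{\mathrm{HS}}

\title[Weak uniqueness without a modulus of continuity]{Stochastic heat equation with nondegenerate diffusion coefficient: weak uniqueness without a modulus of continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stochastic heat equation (SHE)
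$$\partial_tu=\Delta u+g(u)\dot W$$
on the one-dimensional torus, driven by space-time white noise. We prove uniqueness in law for every continuous function $g$ without zeros. This is the analogue, for the scalar SHE, of the Stroock--Varadhan theorem. Jumps are allowed as well: it suffices that $|g|$ has one-sided limits everywhere and is locally bounded away from zero. A continuous $g$ may also vanish, provided $|g|$ is monotone near each zero. The best earlier result for general nondegenerate coefficients, due to Han, assumes H\"older continuity. The proof traps an arbitrary solution between two smooth equations in the directionally convex order, and then uses parabolic scaling to show that these two equations are close, however rough $g$ is. The case of a merely measurable coefficient remains open.
\end{abstract}
\maketitle

\section{Introduction}

Write $\T=\R/\mathbb Z$ and let $\dot W$ be space-time white noise. This paper concerns the equation
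\begin{equation}\label{she}
\partial_tu=\Delta u+g(u)\,\dot W,\qquad u(0)=u_0\in L^2(\T),
\end{equation}
with a Borel coefficient $g:\R\to\R$. Weak solutions and weak mild solutions are defined in Section~\ref{sec:class}. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume that
\begin{equation}\label{hyp}
|g|\text{ has finite one-sided limits at every point},\qquad
\inf_{|z|\le R}|g(z)|>0\quad\text{for all }R>0 .
\end{equation}
Then, for every $u_0\in L^2(\T)$ and $T>0$, all weak solutions of \eqref{she} have the same law on $C([0,T];L^2(\T))$. If moreover $g$ has at most linear growth, then a weak mild solution exists, and every weak mild solution has this law.
\end{theorem}

Every continuous function without zeros satisfies \eqref{hyp}. No H\"older or Dini condition is imposed, the lower bound need not be uniform, and uniqueness needs no growth condition. The theorem also covers $g=1+\one_{(0,\infty)}$, and more generally every $g$ of locally bounded variation that is locally bounded away from zero. The jumps may be dense.

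\subsection{Earlier work on weak uniqueness}
For diffusions in $\R^d$, a continuous and nondegenerate covariance gives uniqueness in law \cite{SV}. For \eqref{she}, the known results are as follows.

\begin{enumerate}
\item On the real line, pathwise uniqueness holds for H\"older exponents above $3/4$ by Mytnik and Perkins \cite{MP}, and at $3/4$ by Li, Xiong and Yang \cite{LXY1}. For $g(z)=|z|^\gamma$ with $\gamma<3/4$, uniqueness in law fails by Mueller, Mytnik and Perkins \cite{MMP}.
\item Bass and Perkins \cite{BP} obtained a Stroock--Varadhan type theorem for parabolic SPDEs. Its hypotheses exclude general pointwise coefficients $g(u(x))$.
\item Han \cite{Han1} used a reflection coupling to prove weak uniqueness for \eqref{she} when $|g|\ge c>0$ and $g$ is globally $\beta$-H\"older with $\beta>2/3$.
\item Han \cite{Han2} then reached every $\beta>0$ by a generalized coupling and a Gaussian expansion whose depth grows as $\beta\downarrow0$. That paper treats bounded $g$ with $u_0\in L^2$ and unbounded $g$ with $u_0\in L^\infty$, and it allows measurable drifts. It leaves open the case of unbounded $g$ with $u_0\in L^2$.
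\item For nonnegative solutions and $g(0)=0$, Mytnik \cite{My} treated $g(z)=z^\gamma$, $1/2<\gamma<1$, by duality. Li, Xiong and Yang \cite{LXY2} treat density-dependent branching noise by comparing arbitrary solutions with reference solutions. The preprint \cite{Conc} treats degenerate concave coefficients and, like the present paper, passes through finite systems of SDEs.
\end{enumerate}

The closest result is \cite{Han2}. Theorem~\ref{thm:main} and Corollary~\ref{cor:drift} below contain its Theorems 1.1 and 1.2, and they settle the case left open there. To our knowledge, uniqueness was not known for general continuous nondegenerate $g$, nor for nondegenerate $g$ with jumps.

\subsection{Generalizations: vanishing coefficients and drifts}
Nondegeneracy enters the uniqueness proof through the following property. Call $a:\R\to[0,\infty)$ \emph{locally almost monotone} if, for every $\theta>1$, the line is covered by open intervals $J$, each carrying a sign $\varsigma\in\{-1,1\}$, such that
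\begin{equation}\label{lam}
a(z)\le\theta\,a(z')\qquad\text{whenever }z,z'\in J\text{ and }\varsigma(z'-z)>0 .
\end{equation}
Such a function is locally bounded. Positive continuous functions and nonnegative monotone functions are examples.

\begin{theorem}[Locally almost monotone coefficients]\label{thm:lam}
If $g$ is Borel and $g^2$ is locally almost monotone, then for every $u_0\in L^2(\T)$ all weak solutions of \eqref{she} have the same law on $C([0,T];L^2(\T))$.
\end{theorem}

This applies to every continuous $g$ such that $|g|$ is monotone in a neighborhood of each zero. For instance, let $g$ be continuous on $[0,\infty)$, vanish only at $0$, and be nondecreasing near $0$. Extending $g$ by zero gives uniqueness in law among nonnegative solutions. The coefficients $(z_+)^\gamma$ and $((z(1-z))_+)^\gamma$ are covered for all $\gamma>0$. In view of \cite{Conc}, we claim no priority for concave examples. The coefficient $|z|^\gamma$ of the counterexample in \cite{MMP} violates \eqref{lam} only at the origin.

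\begin{corollary}[Measurable drift]\label{cor:drift}
Let $g$ satisfy \eqref{hyp} and $c\le|g(z)|\le K(1+|z|)$ with $c>0$. Let $b$ be Borel on $[0,T]\times\T\times\R$ with $|b(t,x,z)|\le K(1+|z|)$. Then, for every $u_0\in L^2(\T)$, the equation
\begin{equation}\label{shedrift}
\partial_tu=\Delta u+b(t,x,u)+g(u)\dot W,\qquad u(0)=u_0,
\end{equation}
has a weak mild solution, and its law on $C([0,T];L^2(\T))$ is unique.
\end{corollary}

\subsection{Main ideas of the proof}
Suppose first that $a=g^2$ is continuous and lies between two positive constants. For any $\theta>1$ there is a smooth $q$ with $q\le a\le\theta q$. Let $P^q_t$ be the semigroup of the SHE with coefficient $\sqrt q$.

The first step is an order relation. A functional $f$ is \emph{directionally convex} if its second derivative has a nonnegative kernel. For such $f$, every solution of \eqref{she} satisfies
\begin{equation}\label{sandwich}
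P^q_tf(u_0)\le \E f(u_t)\le P_t^{\theta q}f(u_0).
\end{equation}
The underlying fact, that interacting diffusions preserve directional convexity, is due to Cox, Fleischmann and Greven \cite{CFG}. It was carried over to the SHE with Lipschitz coefficients by Joseph, Khoshnevisan and Mueller \cite{JKM}; see also \cite{CK}. Comparing an arbitrary adapted volatility with a Markovian one through convexity is classical in dimension one \cite{Haj,EJS}. We prove the version that we need in Section~\ref{sec:comp}.

The second step shows that the two ends of \eqref{sandwich} merge as $\theta\downarrow1$, \emph{uniformly in $q$}. If $u$ has noise variance $q$, then $u(\theta^2t,\theta x)$ has noise variance $\theta q$, with the same function $q$. Multiplying the variance by a constant therefore amounts to a small change of coordinates, and the solution is H\"older continuous in $(t,x)$ with bounds that depend only on $\sup q$. The change of coordinates also changes the length of the torus. Over a time $t$ this has a local effect of order $e^{-c/t}$, so we work on short time steps. We add up the errors using the $L^1$ contraction property of the SHE, which again involves no derivative of $q$.

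If $a$ jumps or vanishes, a smooth $q$ with $q\le a\le\theta q$ need not exist. We then move the solution by a small adapted amount in the direction in which $a$ increases, and apply the upper bound in \eqref{sandwich} to the moved solution. This creates a small drift, which the $L^1$ bound controls.

\subsubsection{Where the method stops}
One-dimensional diffusions are unique in law for every Borel coefficient bounded away from $0$ and $\infty$ \cite{ES}. It is natural to expect the same for \eqref{she}, but we do not prove it. If $g=1+\one_A$, where $A$ and its complement have positive measure in every interval, then continuous minorants and majorants of $g$ stay far apart, and small shifts do not help. The method also does not extend to the vector-valued equations of \cite{Han1}, since directional convexity is not preserved there. We make no statement about pathwise uniqueness.

\section{Preliminaries: notation and lattice approximation}

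\subsection{Notation and solution class}\label{sec:class}
Put $H=L^2(\T)$, with inner product $\langle\cdot,\cdot\rangle$, and let $\|\cdot\|_p$ be the spatial $L^p$ norm. The heat semigroup is $S_t=e^{t\Delta}$, with kernel $p_t$. Filtrations satisfy the usual conditions, and $W$ is a white noise relative to the filtration. We write $S_t\gamma\,dW$ for multiplication of the noise by $\gamma$, followed by $S_t$.

Let $g$ be locally bounded. A \emph{weak solution} of \eqref{she} is an adapted process $u$, on some filtered space carrying $W$, with the following properties. Its paths lie in $C([0,T];H)$ and start at $u_0$, it is jointly continuous on $(0,T]\times\T$, and
\begin{equation}\label{weakform}
\langle u_t,\varphi\rangle=\langle u_s,\varphi\rangle+\int_s^t\langle u_r,\varphi''\rangle\,dr+\int_s^t\!\!\int_\T g(u_r(y))\varphi(y)\,W(dr,dy)
\end{equation}
for $0<s<t\le T$ and $\varphi\in C^\infty(\T)$.

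When $g$ has linear growth, a \emph{weak mild solution} is an adapted process with paths in $C([0,T];H)$ such that
$$u_t=S_tu_0+\int_0^tS_{t-r}\,g(u_r)\,dW_r .$$
For \eqref{shedrift} one adds the term $\int_0^tS_{t-r}b(r,\cdot,u_r)\,dr$. This includes the solution classes of \cite{Han1,Han2}. The weak and mild forms are converted into each other by testing against the Fourier basis.

Suppose that $|g|,|b|\le K(1+|z|)$. The operator $S_t\gamma$ has squared Hilbert--Schmidt norm at most $Ct^{-1/2}\|\gamma\|_2^2$. The factorization method \cite[Section~5.3]{DPZ} and Gronwall's lemma then give the standard bound
\begin{equation}\label{energy}
\E\sup_{t\le\tau}\|u_t\|_2^p\le C(p,K,T,\|u_0\|_2),\qquad p<\infty,
\end{equation}
whenever $u$ is a weak mild solution up to a stopping time $\tau\le T$.

\begin{lemma}[Regularity at positive times]\label{lem:reg}
If $|g(z)|\le K(1+|z|)$, then every weak mild solution of \eqref{she} is a weak solution. For $s>0$ it satisfies $\E\sup_{[s,T]\times\T}|u|\le C(s,K,T,\|u_0\|_2)$.
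\end{lemma}

\begin{proof}
We have $\|p_t^2\|_4\le Ct^{-7/8}$. The Burkholder--Davis--Gundy, Minkowski and Young inequalities, together with \eqref{energy}, give
$$\E\|u_t-S_tu_0\|_8^8\le C\,\E\Big(\int_0^t(t-r)^{-7/8}\|g(u_r)\|_2^2\,dr\Big)^4\le C .$$
Hence $\E\|g(u_t)\|_8^8$ is bounded for $t\in[s/2,T]$. Restart the equation at $s/2$. By factorization, the stochastic convolution is a constant multiple of $\int_{s/2}^t(t-r)^{-4/5}S_{t-r}Y_r\,dr$, where
$$Y_r=\int_{s/2}^r(r-r')^{-1/5}S_{r-r'}\,g(u_{r'})\,dW_{r'} .$$
Since $\|p_t^2\|_1\le Ct^{-1/2}$ and $\frac25+\frac12<1$, the same inequalities show that $\E\|Y_r\|_8^8$ is bounded. Finally, $\|S_t\|_{L^8\to L^\infty}\le Ct^{-1/16}$ and $\frac45+\frac1{16}<\frac78$. By H\"older's inequality, the factorization integral maps $L^8([s/2,T]\times\T)$ boundedly into the continuous functions.
\end{proof}

\subsection{Smooth coefficients and the lattice}
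Let $\mathcal Q_\Lambda$ be the set of functions $q=\sigma^2\le\Lambda$, where $\sigma\ge0$ is smooth and all its derivatives are bounded. The \emph{$q$-equation} is the SHE with coefficient $\sigma$. It has a unique strong solution from each $w\in H$, and its Markov semigroup is denoted by $P_t^q$.

Until the end of Section~\ref{sec:cont}, constants $C$ depend only on $\Lambda$, $T$ and the order of the moment considered. Constants that depend on derivatives of $q$ are written $C_q$. If $u$ solves the $q$-equation from $w$, then $Z_t=u_t-S_tw$ is centered and satisfies the usual estimate \cite[Chapter~3]{Wal}
\begin{equation}\label{incr}
\|Z_t(x)-Z_{t'}(x')\|_{L^p(\Omega)}\le C\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big),\qquad Z_0=0 .
\end{equation}
Let $\|\cdot\|_{C^{1/4}}$ be the supremum norm plus the $1/4$-H\"older seminorm. Kolmogorov's criterion gives
\begin{equation}\label{holder}
\E\|u_t\|_{C^{1/4}}\le\|w\|_{C^{1/4}}+C .
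\end{equation}

In the rest of this section we also allow the circle $\T_L=\R/L\mathbb Z$ with $L\in[4/5,1]$. Let $L/h$ be an integer, let $I_i=[ih,(i+1)h)$, and let $\Pi_h$ be the orthogonal projection onto functions that are constant on each $I_i$. We identify such functions with vectors. Set
$$(\Delta_hy)_i=h^{-2}(y_{i+1}-2y_i+y_{i-1}),\qquad S_t^h=e^{t\Delta_h}\Pi_h ,$$
and let $p_t^h$ be the kernel of $S_t^h$.

The eigenvalues of $-\Delta_h$ are $4h^{-2}\sin^2(\pi kh/L)\ge16k^2$, with $|k|\le L/(2h)$. For fixed $k$, the eigenvalue and eigenfunction converge to those of $-\Delta$ as $h\to0$. Thus $S_t^h\to S_t$ strongly, and dominated convergence gives
\begin{equation}\label{kernel}
p_t^h(x,y)\le Ct^{-1/2},\qquad\int_0^T\|S_t^h-S_t\|_{\HS}^2\,dt\longrightarrow0 .
\end{equation}
The lattice version of the $q$-equation is
\begin{equation}\label{lattice}
dX_i=(\Delta_hX)_i\,dt+h^{-1/2}\sigma(X_i)\,dB_i,\qquad X(0)=\Pi_hw,
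\end{equation}
where $B_i(t)=h^{-1/2}W([0,t]\times I_i)$ are independent Brownian motions.

An \emph{It\^o field} is a process
\begin{equation}\label{ito}
v_t=S_tv_0+\int_0^tS_{t-s}\beta_s\,ds+\int_0^tS_{t-s}\gamma_s\,dW_s ,
\end{equation}
where $v_0$ is $\F_0$-measurable with $\|v_0\|_2$ bounded, and $\beta,\gamma$ are bounded predictable fields. We write $v^h$ for the process obtained by replacing $S$ with $S^h$ in \eqref{ito}, keeping $v_0,\beta,\gamma$ unchanged. The next lemma is standard (compare \cite{Gy}).

\begin{lemma}[Lattice convergence]\label{lem:conv}
As $h\to0$, we have $\E\|v_t^h-v_t\|_2^2\to0$ for every It\^o field $v$. If $u$ solves the $q$-equation from $w$ and $X$ solves \eqref{lattice}, then $\E\|X(t)-u_t\|_2^2\to0$. Both convergences hold for each $t$, boundedly on $[0,T]$.
\end{lemma}

\begin{proof}
The first claim follows from It\^o's isometry, \eqref{kernel} and strong convergence. Apply it to $v=u$. Since $X(t)=S_t^hw+\int_0^tS^h_{t-s}\sigma(X(s))\,dW_s$, we have
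$$\E\|X(t)-u^h_t\|_2^2\le C_q\int_0^t(t-s)^{-1/2}\,\E\|X(s)-u_s\|_2^2\,ds .$$
By Fatou's lemma, the bounded function $\phi(t)=\limsup_h\E\|X(t)-u_t\|_2^2$ satisfies $\phi(t)\le C_q\int_0^t(t-s)^{-1/2}\phi(s)\,ds$. Hence $\phi=0$.
\end{proof}

Let $\Lip$ be the set of $\Phi:H\to\R$ with $|\Phi(w)-\Phi(w')|\le\|w-w'\|_1$. The following two estimates involve no derivative of $q$.

\begin{lemma}[Contraction and locality]\label{lem:local}
Let $q\in\mathcal Q_\Lambda$.
\begin{enumerate}
\item The operator $P_t^q$ maps $\Lip$ into itself.
\item Let $L\in[4/5,1]$ be rational. Let $u,u'$ solve the $q$-equation on $\T,\T_L$, from continuous data $w,w'$, with noises that agree on $J=[-3/8,3/8]$. Then, for $|x|\le1/4$ and $0<t\le1$,
$$\E|u_t(x)-u'_t(x)|\le\sup_J|w-w'|+C\big(1+\|w\|_\infty+\|w'\|_\infty\big)e^{-1/(256t)} .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X,X'$ be two lattice solutions driven by the same Brownian motion at site $i$. Apply It\^o's formula to $\psi_\epsilon(X_i-X_i')$, where $\psi_\epsilon(z)=(z^2+\epsilon^2)^{1/2}$. Since $z^2\psi_\epsilon''(z)\le\epsilon$ and $\sigma$ is Lipschitz, the second-order term disappears as $\epsilon\to0$. Hence $m_i(t)=\E|X_i(t)-X_i'(t)|$ is absolutely continuous, and
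\begin{equation}\label{kato}
\dot m_i\le(\Delta_hm)_i\qquad\text{for a.e. }t .
\end{equation}

For (1), drive two solutions on $\T$ by the same noise, sum \eqref{kato} over $i$, and let $h\to0$. This gives $\E\|u_t-u_t'\|_1\le\|w-w'\|_1$.

For (2), let $h\to0$ along values for which $1/h$, $L/h$ and $3/(8h)$ are integers. Then \eqref{kato} holds for every cell of $J$ except the two extreme ones. On all cells of $J$, \eqref{kernel} gives $m_i\le M:=\|w\|_\infty+\|w'\|_\infty+C$. Let $x_i$ be the midpoint of $I_i$. For $\kappa>0$, the function
$$\sup_J|w-w'|+Me^{\kappa_ht}\frac{\cosh(\kappa x_i)}{\cosh(\kappa(3/8-h/2))},\qquad\kappa_h=2h^{-2}(\cosh(\kappa h)-1),$$
solves the discrete heat equation. It dominates $m$ at time $0$ and on the two extreme cells, so it dominates $m$ throughout by the discrete maximum principle. Let $h\to0$. For almost every $|x|\le1/4$, and then for all such $x$ by continuity, we obtain the bound $\sup_J|w-w'|+2Me^{\kappa^2t-\kappa/8}$. Take $\kappa=1/(16t)$.
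\end{proof}

\section{The comparison with respect to an arbitrary solution}\label{sec:comp}

Let $\mathcal C$ consist of the functionals
$$f(w)=G(\langle w,\varphi_1\rangle,\dots,\langle w,\varphi_m\rangle),$$
where $\varphi_k\in L^\infty(\T)$ and $G$ is smooth, with bounded derivatives of every order at least two. Their derivatives have the kernels
$$Df(w)(x)=\sum_k\partial_kG\,\varphi_k(x),\qquad D^2f(w)(x,y)=\sum_{k,l}\partial_k\partial_lG\,\varphi_k(x)\varphi_l(y).$$
We write $\|Df\|_\infty$ and $\|D^2f\|_\infty$ for the suprema over all arguments; the first may be infinite. Let $\mathcal C_+$ be the cone of $f\in\mathcal C$ with $D^2f\ge0$ pointwise. The positivity in the next lemma is that of \cite{CFG}.

\begin{lemma}[Derivatives of the lattice semigroup]\label{lem:deriv}
Let $q\in\mathcal Q_\Lambda$ and $f\in\mathcal C_+$. Put $F(t,y)=\E f(X(t))$, where $X$ solves \eqref{lattice} from $y$. Then, for $t\le T$ and all $i,j$,
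$$|\partial_iF|\le h\|Df\|_\infty,\qquad0\le\partial_i\partial_jF\le C_qh^2\|D^2f\|_\infty ,$$
with $C_q$ independent of $h$.
\end{lemma}

\begin{proof}
The coefficients of \eqref{lattice} are smooth with bounded derivatives. So $F$ is smooth, its derivatives have polynomial growth, and
$$\partial_tF=\mathcal LF,\qquad\mathcal L=\sum_k(\Delta_hy)_k\partial_k+\frac1{2h}\sum_kq(y_k)\partial_k^2 .$$
Write $F_i=\partial_iF$ and $F_{ij}=\partial_i\partial_jF$, and let $\Delta_h^{(i)}$ act on the index $i$. Differentiating the equation gives
\begin{align*}
\partial_tF_i&=\Big(\mathcal L+\Delta_h^{(i)}+\frac{q'(y_i)}{2h}\partial_i\Big)F_i,\\
\partial_tF_{ij}&=\Big(\mathcal L+\Delta_h^{(i)}+\Delta_h^{(j)}+\frac{q'(y_i)}{2h}\partial_i+\frac{q'(y_j)}{2h}\partial_j\Big)F_{ij}+\frac{q''(y_i)}{2h}\one_{i=j}F_{ij}.
\end{align*}
Both operators in parentheses are Markov generators. The first has no accompanying potential, so $|F_i|\le\sup_{k,y}|F_k(0,y)|\le h\|Df\|_\infty$.

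For the second, let $\mathsf i,\mathsf j$ be independent random walks with generator $\Delta_h$, started at $i,j$. Given these walks, let $Y$ solve \eqref{lattice} from $y$, with the extra drift $(2h)^{-1}q'(Y_k)(\one_{\mathsf i_s=k}+\one_{\mathsf j_s=k})$ in coordinate $k$. The Feynman--Kac formula reads
$$F_{ij}(t,y)=\E\Big[F_{\mathsf i_t\mathsf j_t}(0,Y_t)\exp\Big(\frac1{2h}\int_0^tq''(Y_{\mathsf i_s}(s))\one_{\mathsf i_s=\mathsf j_s}\,ds\Big)\Big].$$
At time $0$ we have $0\le F_{kl}\le h^2\|D^2f\|_\infty$. In particular $F_{ij}\ge0$.

Let $A_t=h^{-1}\int_0^t\one_{\mathsf i_s=\mathsf j_s}\,ds$. By \eqref{kernel}, $\E A_t=\int_0^tp^h_{2s}(ih,jh)\,ds\le C\sqrt t$, for all starting points. Khasminskii's lemma and the Markov property now bound $\E\exp(\|q''\|_\infty A_T/2)$ uniformly in $h$.
\end{proof}

\begin{lemma}[Comparison]\label{lem:comp}
Let $v$ be an It\^o field \eqref{ito}, let $q\in\mathcal Q_\Lambda$, and let $f\in\mathcal C_+$. Put $e=t\|Df\|_\infty\sup|\beta|$, with $e=0$ if $\beta=0$.
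\begin{enumerate}
\item If $\gamma^2\le q(v)$ a.e., then $\E[f(v_t)\mid\F_0]\le P_t^qf(v_0)+e$.
\item If $\gamma^2\ge q(v)$ a.e., then $\E[f(v_t)\mid\F_0]\ge P_t^qf(v_0)-e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinates of $v^h$ satisfy
$$dv_i^h=(\Delta_hv^h)_i\,ds+h^{-1}\int_{I_i}\beta_s\,dy\,ds+h^{-1}\int_{I_i}\gamma_s\,W(ds,dy),$$
and their martingale parts are orthogonal. With $F$ as in Lemma~\ref{lem:deriv}, It\^o's formula shows that $s\mapsto F(t-s,v_s^h)$ is a martingale plus the time integral of
$$\sum_i\frac{F_i}h\int_{I_i}\beta_s\,dy+\frac12\sum_i\frac{F_{ii}}{h^2}\int_{I_i}\big(\gamma_s^2-q(v_s^h)\big)\,dy .$$
In case (1), $\gamma_s^2-q(v_s^h)\le\|q'\|_\infty|v_s-v_s^h|$. By Lemma~\ref{lem:deriv}, for every $A\in\F_0$,
$$\E\big[\one_A\big(f(v_t^h)-F(t,\Pi_hv_0)\big)\big]\le e\,\PP(A)+C_q\|D^2f\|_\infty\int_0^t\E\|v_s-v_s^h\|_1\,ds .$$
Let $h\to0$, with $q$ fixed. By Lemma~\ref{lem:conv} the last term vanishes, and the left side tends to $\E[\one_A(f(v_t)-P_t^qf(v_0))]$. Case (2) is symmetric.
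\end{proof}

\section{Continuity in the strength of the noise}\label{sec:cont}

Throughout this section, $\theta\in(1,5/4]$ is rational. Define
$$d_t^{q,\theta}(w)=\sup_{\Phi\in\Lip}\big|P_t^{\theta q}\Phi(w)-P_t^q\Phi(w)\big|,\qquad
\omega_\Lambda(\theta,w)=\sup_{q\in\mathcal Q_\Lambda}\ \sup_{t\le T}\ d_t^{q,\theta}(w).$$
The central estimate of the paper is uniform over the whole class $\mathcal Q_\Lambda$.

\begin{proposition}\label{prop:cont}
The function $\omega_\Lambda(\theta,\cdot)$ is bounded by $C$, is $2$-Lipschitz for the $L^1$ norm, and satisfies
\begin{equation}\label{rate}
\omega_\Lambda(\theta,w)\le C\big(1+\|w\|_{C^{1/4}}\big)(\theta-1)^{1/50}.
\end{equation}
Consequently $\omega_\Lambda(\theta,w)\to0$ as $\theta\downarrow1$, for every $w\in H$.
\end{proposition}

Fix $q\in\mathcal Q_\Lambda$, $w\in H$ and $0<t\le1$. Let $u$ and $\tilde u$ solve the $q$-equation and the $\theta q$-equation from $w$. Let $Z,\tilde Z$ be their centered parts, as in \eqref{incr}, and put
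$$\mathcal G=\E\langle\tilde Z_t,1\rangle^2-\E\langle Z_t,1\rangle^2=\E\langle\tilde u_t,1\rangle^2-\E\langle u_t,1\rangle^2 .$$
Because the two laws are ordered, this single number controls their distance.

\begin{lemma}[The variance gap controls the law]\label{lem:gap}
We have $0\le\mathcal G\le C$ and $d_t^{q,\theta}(w)\le C\mathcal G^{1/4}$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:comp}(2), applied to $v=\tilde u$, gives $\E f(\tilde u_t)\ge\E f(u_t)$ for all $f\in\mathcal C_+$. In particular $\mathcal G\ge0$, while $\mathcal G\le C$ by \eqref{incr}. For any $f\in\mathcal C$, both functionals $\frac12\|D^2f\|_\infty\langle\cdot,1\rangle^2\pm f$ belong to $\mathcal C_+$. Therefore
\begin{equation}\label{gapf}
|\E f(\tilde u_t)-\E f(u_t)|\le\tfrac12\|D^2f\|_\infty\,\mathcal G .
\end{equation}

Let $\Phi\in\Lip$. Divide $\T$ into $m$ equal cells $I_j$, write $\Pi=\Pi_{1/m}$, and let $\zeta_j$ be independent standard Gaussians. Define
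$$f(v)=\E\,\Phi\Big(S_tw-\Pi S_tw+\Pi v+m^{-1/2}\sum_j\zeta_j\one_{I_j}\Big).$$
As a function $G$ of the cell averages $\langle v,m\one_{I_j}\rangle$, this is the Gaussian smoothing, at scale $m^{-1/2}$, of a function that is $m^{-1}$-Lipschitz in each variable. Hence $f\in\mathcal C$ and $|\partial_j\partial_kG|\le m^{-1/2}$, so that $\|D^2f\|_\infty\le m^{3/2}$. By \eqref{incr},
$$\E|f(u_t)-\Phi(u_t)|\le\E\|Z_t-\Pi Z_t\|_1+m^{-1/2}\le Cm^{-1/2},$$
and likewise for $\tilde u$. With \eqref{gapf}, this gives $d_t^{q,\theta}(w)\le Cm^{-1/2}+m^{3/2}\mathcal G$. Take $m=\lceil\mathcal G^{-1/2}\rceil$, or let $m\to\infty$ if $\mathcal G=0$.
\end{proof}

\begin{lemma}[Scaling bounds the variance gap]\label{lem:scale}
Suppose that $K=1+\|w\|_{C^{1/4}}$ is finite, and put $\epsilon=(\theta-1)^{1/4}+e^{-1/(256t)}$. Then $\mathcal G\le C(K\epsilon)^{1/3}$.
\end{lemma}

\begin{proof}
It suffices to show that, for all $x,y\in\T$,
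\begin{equation}\label{cov}
\big|\E\tilde Z_t(x)\tilde Z_t(y)-\E Z_t(x)Z_t(y)\big|\le C(K\epsilon)^{1/3},
\end{equation}
and then to integrate in $x$ and $y$. After a rotation of $\T$, we may assume that $x,y\in[-1/4,1/4]$. The left side of \eqref{cov} depends only on the separate laws of $u$ and $\tilde u$, so we may couple them as we wish.

Set $u'_s(z)=u_{\theta^2s}(\theta z)$, a field on $\T_{1/\theta}$. The field $\dot W'(s,z)=\theta^{3/2}\dot W(\theta^2s,\theta z)$ is a white noise on this circle, and
$$\partial_su'=\Delta u'+\theta^{1/2}\sigma(u')\dot W',\qquad u'_0(z)=w(\theta z).$$
Thus $u'$ solves the $\theta q$-equation. Drive $\tilde u$ by a white noise on $\T$ that equals $W'$ on $J=[-3/8,3/8]$ and is independent of $W'$ elsewhere. On $J$ we have $|w(z)-w(\theta z)|\le K(\theta-1)^{1/4}$. Lemma~\ref{lem:local}(2), applied to $\theta q$, therefore gives
$$\E|\tilde u_t(z)-u'_t(z)|\le CK\epsilon,\qquad|z|\le1/4 .$$

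Subtracting the means, $N=\tilde Z_t(z)-Z_{\theta^2t}(\theta z)$ satisfies $\|N\|_{L^1(\Omega)}\le CK\epsilon$. It also satisfies $\|N\|_{L^4(\Omega)}\le C$, by \eqref{incr}. Interpolation yields $\|N\|_{L^2(\Omega)}\le C(K\epsilon)^{1/3}$. By \eqref{incr} again,
$$\|Z_{\theta^2t}(\theta z)-Z_t(z)\|_{L^2(\Omega)}\le C(\theta-1)^{1/4}\le C(K\epsilon)^{1/3}.$$
Hence $\|\tilde Z_t(z)-Z_t(z)\|_{L^2(\Omega)}\le C(K\epsilon)^{1/3}$ for $z=x$ and $z=y$. The Cauchy--Schwarz inequality gives \eqref{cov}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cont}]
By \eqref{incr}, both $P_t^q\Phi(w)$ and $P_t^{\theta q}\Phi(w)$ lie within $C$ of $\Phi(S_tw)$. This proves boundedness. The Lipschitz property follows from Lemma~\ref{lem:local}(1).

Let $0<t\le T$, let $n\ge T$ be an integer, and put $\delta=t/n$. For $\Phi\in\Lip$,
$$P_t^{\theta q}\Phi-P_t^q\Phi=\sum_{k=0}^{n-1}P^{\theta q}_{k\delta}\big(P_\delta^{\theta q}-P_\delta^q\big)P^q_{(n-1-k)\delta}\Phi .$$
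Each $P^q_{(n-1-k)\delta}\Phi$ belongs to $\Lip$. We bound the middle factor by Lemmas~\ref{lem:gap} and~\ref{lem:scale}, and then integrate against $P^{\theta q}_{k\delta}$ using \eqref{holder}. The result is
$$d_t^{q,\theta}(w)\le Cn\big(1+\|w\|_{C^{1/4}}\big)\Big((\theta-1)^{1/4}+e^{-n/(256T)}\Big)^{1/12}.$$
The choice $n=\lceil T+64T\log\frac1{\theta-1}\rceil$ proves \eqref{rate}. The last assertion follows because $C^{1/4}$ is dense in $H$.
\end{proof}

\section{Proof of weak uniqueness}

In this section $a=g^2$ is locally almost monotone, and we prove Theorem~\ref{thm:lam}.

\subsection{Smooth minorants}
Fix a smooth probability density $\rho$ supported in $(-1,1)$, and write $\rho_\epsilon=\epsilon^{-1}\rho(\cdot/\epsilon)$. For $R,r>0$, set $\Lambda_R=1+\sup_{[-R,R]}a$ and
$$m_{R,r}(z)=\min\Big(\Lambda_R^{1/2},\ \inf_{|z'-z|<r/4}|g(z')|\Big),\qquad q_{R,r}=(m_{R,r}*\rho_{r/4})^2 .$$
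The function $m_{R,r}$ is bounded and upper semicontinuous. Hence $q_{R,r}\in\mathcal Q_{\Lambda_R}$, and
\begin{equation}\label{minor}
\min\Big(\Lambda_R,\ \inf_{|z'-z|<r/2}a(z')\Big)\le q_{R,r}(z)\le a(z),\qquad z\in\R .
\end{equation}
After a small shift, $q_{R,r}$ is almost a majorant as well.

\begin{lemma}[Shifted majorant]\label{lem:shift}
For $R>0$ and $\theta>1$, there are $\delta\in(0,1]$ and $\eta\in C_c^\infty(\R)$ with $|\eta|\le1$ such that
$$a(z)\le\theta\,q_{R,r}\big(z+r\eta(y)\big)\qquad\text{whenever }|z|\le R,\ \ |y-z|\le\delta,\ \ 0<r\le\delta .$$
\end{lemma}

\begin{proof}
Cover $[-R-1,R+1]$ by finitely many intervals $J_k$ satisfying \eqref{lam}, with signs $\varsigma_k$. Choose nonnegative $\chi_k\in C_c^\infty(J_k)$ with $\sum_k\chi_k\le1$, and with equality on $[-R-1,R+1]$. Put $\eta=\sum_k\varsigma_k\chi_k$. Take $\delta\le1$ so small that $J_k$ contains the $3\delta$-neighborhood of the support of $\chi_k$, for every $k$.

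By \eqref{minor}, it suffices to show that $a(z)\le\theta a(z')$ whenever $|z'-z-r\eta(y)|<r/2$. Both $z$ and $z'$ are within $3\delta$ of $y$, so they lie in every $J_k$ with $\chi_k(y)>0$. If all these intervals have the same sign $\varsigma$, then $\eta(y)=\varsigma$ and $\varsigma(z'-z)>0$, so \eqref{lam} applies. If both signs occur, then \eqref{lam} gives $a(z)\le\theta a(z')$ whatever the order of $z$ and $z'$.
\end{proof}

\subsection{The conditional law at a fixed time}
Let $\mathcal D$ be the class of functionals $G(\langle w,1\rangle,\langle w,\varphi_1\rangle,\dots,\langle w,\varphi_m\rangle)$ with $G\in C_c^\infty$ and smooth $\varphi_k$. Products of such functionals determine laws on finite powers of $H$.

Every $f\in\mathcal D$ is a difference of two elements of $\mathcal C_+$ with bounded first derivative. Indeed, $D^2f(w)$ vanishes unless $\langle w,1\rangle$ lies in some bounded interval. Choose a convex $\psi$ with $\psi''\in C_c^\infty$ and $\psi''\ge\|D^2f\|_\infty$ on that interval, and write
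\begin{equation}\label{split}
f=\big(f+\psi(\langle\cdot,1\rangle)\big)-\psi(\langle\cdot,1\rangle).
\end{equation}

\begin{proposition}\label{prop:cond}
Let $u$ be a weak solution of \eqref{she}. For $0<s<t\le T$, $f\in\mathcal D$ and $R>0$,
$$\limsup_{r\downarrow0}\ \E\Big|\E[f(u_t)\mid\F_s]-P_{t-s}^{q_{R,r}}f(u_s)\Big|\le2\|f\|_\infty\,\PP\Big(\sup_{[s,t]\times\T}|u|\ge R\Big).$$
\end{proposition}

\begin{proof}
Relabel time so that $s=0$. Then $u$ is continuous on $[0,t]\times\T$, and its initial value, written $u_0$ in this proof, is $\F_0$-measurable. The contribution of the event $\{\|u_0\|_\infty\ge R\}$ is accounted for on the right side. Conditioning on its complement, we may assume that $\|u_0\|_\infty<R$.

Fix a rational $\theta\in(1,5/4]$ and take $\delta,\eta$ from Lemma~\ref{lem:shift}. Let $r\le\delta$, and write $q=q_{R,r}=\sigma^2$.

\textbf{Step 1: an adapted shift.}
Let $\kappa_n$ be a smooth probability density supported in $(0,1/n)$, and set
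$$y_s(x)=\iint\kappa_n(s')\kappa_n(x')\,u_{(s-s')_+}(x-x')\,dx'\,ds',\qquad\xi_s(x)=\eta(y_s(x)).$$
These fields are adapted and smooth in $(s,x)$. Almost surely, $y\to u$ uniformly as $n\to\infty$. Define
$$\tau=t\wedge\inf\{s\ge0:\ \|u_s\|_\infty\ge R\ \text{ or }\ \|y_s-u_s\|_\infty\ge\delta\}.$$
Then
\begin{equation}\label{tau}
\limsup_{n\to\infty}\PP(\tau<t)\le\PP\Big(\sup_{[0,t]\times\T}|u|\ge R\Big).
\end{equation}
For $s<\tau$ we have $|(\partial_s-\Delta)\xi|\le C_*$, where the deterministic constant $C_*$ depends only on $n,R,\eta$. Neither $\tau$ nor $C_*$ depends on $r$. By \eqref{minor} and Lemma~\ref{lem:shift},
\begin{equation}\label{trap}
q(u)\le g(u)^2\le\theta q(u+r\xi)\qquad\text{for }s<\tau .
\end{equation}

\textbf{Step 2: two It\^o fields.}
On $[0,\tau]$, put $v=u$ and $\tilde v=u+r\xi$. After $\tau$, let both processes continue as strong solutions of the $q$-equation driven by $W$. By \eqref{weakform}, they are It\^o fields. The coefficients of $v$ are
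$$\beta=0,\qquad\gamma=g(u)\one_{s\le\tau}+\sigma(v)\one_{s>\tau},$$
and those of $\tilde v$ are
$$\tilde\beta=r(\partial_s-\Delta)\xi\,\one_{s\le\tau},\qquad\tilde\gamma=g(u)\one_{s\le\tau}+\sigma(\tilde v)\one_{s>\tau}.$$
By \eqref{trap}, we have $\gamma^2\ge q(v)$ and $\tilde\gamma^2\le\theta q(\tilde v)$ almost everywhere. Also $|\tilde\beta|\le rC_*$ almost everywhere.

\textbf{Step 3: the two bounds meet.}
Let $\Phi\in\mathcal C_+$ with $\|D\Phi\|_\infty\le1$, so that $\Phi\in\Lip$. The noise after $\tau$ is independent of $\F_\tau$. Hence, by Lemma~\ref{lem:local}(1),
$$\big|\E[\Phi(v_t)-\Phi(\tilde v_t)\mid\F_\tau]\big|=\big|P^q_{t-\tau}\Phi(u_\tau)-P^q_{t-\tau}\Phi(u_\tau+r\xi_\tau)\big|\le r .$$
Apply Lemma~\ref{lem:comp}(2) to $v$ and $q$, and Lemma~\ref{lem:comp}(1) to $\tilde v$ and $\theta q$. We obtain
\begin{align*}
P_t^q\Phi(u_0)\le\E[\Phi(v_t)\mid\F_0]&\le\E[\Phi(\tilde v_t)\mid\F_0]+r\\
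&\le P_t^{\theta q}\Phi(u_0+r\xi_0)+(1+TC_*)r\\
&\le P_t^q\Phi(u_0)+\omega_{\Lambda_R}(\theta,u_0)+(2+TC_*)r .
\end{align*}
Use this for suitable multiples of the two terms in \eqref{split}. Since $v_t=u_t$ on $\{\tau=t\}$, it follows that
$$\E\big|\E[f(u_t)\mid\F_0]-P_t^qf(u_0)\big|\le C_f\big(\E\,\omega_{\Lambda_R}(\theta,u_0)+(2+TC_*)r\big)+2\|f\|_\infty\PP(\tau<t),$$
where $C_f$ depends only on $f$. First let $r\downarrow0$. Then let $n\to\infty$, using \eqref{tau}. Finally let $\theta\downarrow1$, using Proposition~\ref{prop:cont} and bounded convergence.
\end{proof}

\subsection{From conditional laws to the path law}

\begin{proof}[Proof of Theorem~\ref{thm:lam}]
Let $u,u'$ be two weak solutions from $u_0$. Fix $0<s<t\le T$ and $f\in\mathcal D$. Both solutions are almost surely bounded on $[s,t]\times\T$. By Proposition~\ref{prop:cond}, there is a single sequence $q_j=q_{R_j,r_j}$ such that
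\begin{equation}\label{common}
P^{q_j}_{t-s}f(u_s)\to\E[f(u_t)\mid\F_s],\qquad P^{q_j}_{t-s}f(u'_s)\to\E[f(u'_t)\mid\F'_s]\qquad\text{in }L^1 .
\end{equation}
By Lemma~\ref{lem:local}(1), uniformly in $j$,
$$\big|\E P^{q_j}_{t-s}f(u_s)-P^{q_j}_{t-s}f(u_0)\big|\le\E\min\big(2\|f\|_\infty,\ \|Df\|_\infty\|u_s-u_0\|_1\big).$$
The same bound holds for $u'$. So $|\E f(u_t)-\E f(u_t')|$ is at most the sum of the two right sides, which tends to $0$ as $s\downarrow0$. Thus the one-time marginals agree.

Let $0<t_1<\dots<t_k\le T$, and suppose that the joint laws at $t_1,\dots,t_{k-1}$ agree. Take $f_1,\dots,f_k\in\mathcal D$ and apply \eqref{common} with $s=t_{k-1}$, $t=t_k$ and $f=f_k$. Then
$$\E\prod_{i\le k}f_i(u_{t_i})=\lim_{j\to\infty}\E\Big[P^{q_j}_{t_k-t_{k-1}}f_k(u_{t_{k-1}})\prod_{i<k}f_i(u_{t_i})\Big],$$
and the right side is unchanged when $u$ is replaced by $u'$. By induction, all finite-dimensional distributions agree. They determine the law on $C([0,T];H)$.
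\end{proof}

For continuous $g$ without zeros, this already proves the uniqueness in Theorem~\ref{thm:main}.

\section{Jumps, existence and drifts}

\subsection{Coefficients with jumps}
We first check that the values of $g$ at its jump points play no role. The proof uses the standard Gaussian barrier for uniformly parabolic operators.

\begin{lemma}[Small ball estimate]\label{lem:ball}
Let $u$ be a weak solution of \eqref{she}, and suppose that $0<\lambda\le g^2\le\Lambda$ on $[-R,R]$. For $0<s<t\le T$, $x\in\T$, $z\in\R$ and $\epsilon>0$,
$$\PP\Big(|u_t(x)-z|\le\epsilon,\ \sup_{[s,t]\times\T}|u|<R\Big)\le e^{1/(2\Lambda)}\Big(\frac{\epsilon^2}{t-s}\Big)^{\lambda/(2\Lambda)} .$$
\end{lemma}

\begin{proof}
Let $\gamma=g(u)$ from time $s$ until the first time that $\|u\|_\infty\ge R$, and let $\gamma=\sqrt\lambda$ afterwards. For $r\in[s,t]$, put
$$M_r=S_{t-s}u_s(x)-z+\int_s^r\!\!\int_\T p_{t-r'}(x-y)\gamma_{r'}(y)\,W(dr',dy),\qquad\ell_r=\epsilon^2+\int_r^t\|p_{t-r'}\|_2^2\,dr'.$$
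On the event in question, $M_t=u_t(x)-z$. Moreover $d[M]_r=\alpha_r\,(-d\ell_r)$ with $\lambda\le\alpha_r\le\Lambda$.

Set $\mu=\lambda/(2\Lambda)$ and $\Psi_r=\ell_r^{-\mu}\exp(-M_r^2/(2\Lambda\ell_r))$. By It\^o's formula, the drift of $\Psi$ with respect to $-d\ell$ is
$$\Psi\Big(\frac{\lambda-\alpha}{2\Lambda\ell}+\frac{(\alpha-\Lambda)M^2}{2\Lambda^2\ell^2}\Big)\le0 .$$
Since $\|p_r\|_2\ge1$, it follows that $\E\Psi_t\le\ell_s^{-\mu}\le(t-s)^{-\mu}$. On $\{|M_t|\le\epsilon\}$ we have $\Psi_t\ge\epsilon^{-2\mu}e^{-1/(2\Lambda)}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Uniqueness.}
By \eqref{hyp}, $a=g^2$ is locally bounded, and its set $N$ of discontinuities is countable. Put $a_+(z)=a(z+)$. Letting $\epsilon\to0$ and then $R\to\infty$ in Lemma~\ref{lem:ball} shows that $\PP(u_t(x)\in N)=0$ for all $t>0$ and $x\in\T$. So every weak solution also solves the equation with coefficient $\operatorname{sgn}(g)\sqrt{a_+}$.

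The function $a_+$ is locally almost monotone. To see this, fix $z$ and $\theta>1$. Since $a(z\pm)>0$, there is an open interval $J\ni z$ such that $a_+$ is within a factor $\theta^{1/2}$ of $a(z-)$ on $J\cap(-\infty,z)$, and within a factor $\theta^{1/2}$ of $a(z+)$ on $J\cap[z,\infty)$. Then \eqref{lam} holds with $\varsigma=1$ if $a(z-)\le a(z+)$, and with $\varsigma=-1$ otherwise. Theorem~\ref{thm:lam} gives uniqueness. Under linear growth, it covers all weak mild solutions by Lemma~\ref{lem:reg}.

\textbf{Existence.}
Assume linear growth, and put $g_n=(|g|\wedge n)*\rho_{1/n}$. These functions are Lipschitz. Uniformly in $n$, they have linear growth and are locally bounded away from zero. Also $g_n(z_n)\to|g(z)|$ whenever $z_n\to z\notin N$.

Let $u^n$ solve \eqref{she} with coefficient $g_n$. By \eqref{energy}, factorization and the compactness of $S_t$, their laws are tight on $C([0,T];H)$, as in \cite{GG}. Passing to a subsequence and a Skorokhod representation, we may assume that $u^n\to u$ almost surely in this space.

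For fixed $t>0$, $x$ and $z$, Lemmas~\ref{lem:reg} and~\ref{lem:ball} give
$$\lim_{\epsilon\downarrow0}\ \sup_n\PP(|u^n_t(x)-z|\le\epsilon)=0 .$$
Integrate in $(t,x)$ and use the convergence of $u^n$ to $u$ in measure. This shows that $u\notin N$ almost everywhere on $\Omega\times[0,T]\times\T$. Hence $g_n(u^n)^2\to g(u)^2$ in measure. The convergence also holds in $L^1$, because $u^n\to u$ in $L^2(\Omega\times[0,T]\times\T)$ by \eqref{energy}.

We can therefore pass to the limit in the martingale problem. For smooth $\varphi$, the process
$$\langle u_t-u_0,\varphi\rangle-\int_0^t\langle u_r,\varphi''\rangle\,dr$$
is a continuous martingale in the filtration of $u$, with bracket $\int_0^t\langle g(u_r)^2,\varphi^2\rangle\,dr$. These martingales define an orthogonal martingale measure \cite[Chapter~2]{Wal}. By L\'evy's characterization, integrating $1/g(u)$ against it produces a white noise $W$. With this noise, $u$ is a weak mild solution.
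\end{proof}

\subsection{Extension to a measurable drift}
As in \cite{Han2}, we use a localized Girsanov argument.

\begin{proof}[Proof of Corollary~\ref{cor:drift}]
Let $u$ be a weak mild solution of either \eqref{she} or \eqref{shedrift}. Put $\phi_t=b(t,\cdot,u_t)/g(u_t)$, so that $\|\phi_t\|_2\le C(1+\|u_t\|_2)$. Define
$$\mathcal E_t=\exp\Big(\pm\int_0^t\langle\phi_s,dW_s\rangle-\frac12\int_0^t\|\phi_s\|_2^2\,ds\Big),$$
with the sign $+$ for \eqref{she} and $-$ for \eqref{shedrift}. Let $\tau_k=T\wedge\inf\{t:\|u_t\|_2\ge k\}$.

By Novikov's criterion and Girsanov's theorem, $\mathbb Q_k=\mathcal E_{\tau_k}\PP$ is a probability measure under which $u$ solves the other equation up to $\tau_k$. By \eqref{energy}, $\mathbb Q_k(\tau_k<T)\le Ck^{-2}$. Hence $\E\mathcal E_T\ge\mathbb Q_k(\tau_k=T)\to1$. So $\mathbb Q=\mathcal E_T\PP$ is a probability measure equivalent to $\PP$, under which $u$ solves the other equation on all of $[0,T]$.

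Starting from the solution of \eqref{she} given by Theorem~\ref{thm:main}, we obtain existence. Conversely, start from any solution of \eqref{shedrift}. Its law under $\mathbb Q$ is determined by Theorem~\ref{thm:main}. The $\mathbb Q$-white noise $\widetilde W$ is the integral of $1/g(u)$ against the martingale part of $u$, so the joint law of $(u,\widetilde W)$ under $\mathbb Q$ is determined too. Since
$$\frac{d\PP}{d\mathbb Q}=\exp\Big(\int_0^T\langle\phi_s,d\widetilde W_s\rangle-\frac12\int_0^T\|\phi_s\|_2^2\,ds\Big),$$
the law of $u$ under $\PP$ is unique.
\end{proof}

\end{document}
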